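\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainresult}{Main Result}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\M}{\overline{M}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Bp}{\mathbf{B}_{+}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sech}{sech}

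\begin{document}

\title[Elliptic $m$-fold points]{Elliptic $m$-fold points in the\\ log minimal model program for $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at every positive slope and in large genus, the log minimal model program for $\M_g$ modifies a boundary stratum $\M_{h,n}$ along exactly the same locus as the program for $\M_{h,n}$ itself. For $m\le 10$ we embed the spaces of $m$-stable curves in the resulting models, confirming Smyth's prediction that elliptic $m$-fold points appear at slope $12-m$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hassett--Keel program asks how the birational model of $\M_g$ defined by $s\lambda-\delta$ changes as the slope $s$ decreases, and which singular curves its points represent. Allowing marked points, we set
\begin{align*}
&D(s):=s\lambda+\psi-\delta,\\
&R(s):=\oplus_{k\ge 0}H^0(\Mb_{g,n},kD(s)),\\
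&\M_{g,n}^s:=\Proj R(s),
\end{align*}
where $s\in\mathbb{Q}$ and $k$ is sufficiently divisible. In genus one, Smyth \cite{SmythII} answered these questions by means of his spaces $\M_{1,n}(m)$ of $m$-stable curves \cite{SmythI}, whose singularities are nodes and elliptic $l$-fold points with $l\le m$. These spaces are normal \cite{LP}, so his result reads as follows.

\begin{thm}[Smyth]
$D(s)$ is big on $\M_{1,n}$ iff $s>12-n$. If $m<n$ and $s\in(11-m,12-m)$, then $\M_{1,n}^s=\M_{1,n}(m)$.
\end{thm}

Attaching a fixed smooth $n$-pointed curve $X$ of genus $g-h-n+1$ defines a finite map
\[
i_X:\Mb_{h,n}\rightarrow\Mb_g,\qquad i_X^*D(s)=D(s).
\]
Because $D(s)$ is compatible with gluing, Smyth proposed that his theorem describes part of the program for $\M_g$, and he predicted that elliptic $m$-fold points enter that program at slope $12-m$. Restriction of sections proves only one half of such a statement: a base point on $\M_{h,n}$ is a base point on $\M_g$. The other half requires one to extend sections from a subvariety of large codimension. Our main result does this. We write $\Bp$ for the augmented base locus, i.e.\ the locus where the map defined by a large multiple of a divisor fails to be an isomorphism onto its image.

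\begin{mainresult}
Fix $h\ge0$ and $n\ge1$ with $2h-2+n>0$, and a rational number $s>0$. If $g$ is sufficiently large and $X$ is very general, then
\begin{enumerate}
\item $i_X^{-1}\,\Bp\big(\M_g,D(s)\big)=\Bp\big(\M_{h,n},D(s)\big)$.
\item If $h=1$ and $s\in(11-m,12-m)$, where $1\le m\le10$ and $m<n$, then $i_X$ induces a closed immersion
\[
\M_{1,n}(m)\hookrightarrow\M_g^s.
\]
\end{enumerate}
\end{mainresult}

Sections of $kD(s)$ on $\Mb_g$ extend to curves with elliptic $m$-fold points (Section \ref{S:mfold}). We call such a curve \emph{$s$-semistable} if some section of positive degree does not vanish there.

\begin{cor}
Fix $m\ge1$ and a rational number $s>0$, and let $g$ be sufficiently large.
\begin{enumerate}
\item The general union of an elliptic curve and a curve of genus $g-m$, meeting in $m$ nodes, lies in $\Bp(D(s))$ iff $s\le12-m$.
\item Suppose $m\le10$. The general irreducible curve of genus $g$ with an elliptic $m$-fold point is $s$-semistable if $s\in(11-m,12-m)$, and is not $s$-semistable if $s>12-m$.
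\end{enumerate}
\end{cor}

\begin{remarks}
\begin{enumerate}
\item[]
\item The canonical class has slope $13/2$. Below this slope, and in particular for $m\ge6$, the minimal model program does not apply. We neither assume nor prove that $R(s)$ is finitely generated there, and we do not describe all of $\M_g^s$.
\item The bound $m\le10$ is used because $\Mb_{1,n}(m)$ must be log terminal. For $m=11$, the last case of positive slope, we obtain only the statements about base loci. We do not compute the required lower bound on $g$.
\end{enumerate}
\end{remarks}

Let us compare this with earlier work. For arbitrary $g$, Hassett and Hyeon \cite{HH1,HH2} constructed the steps at slopes $11$ and $10$, which are the cases $m=1,2$ of Smyth's prediction. Alper, Fedorchuk, Smyth, and van der Wyck \cite{AFSW} constructed the step at slope $39/4$. Further steps are predicted in \cite{AFS}, and Tasin and Viviani \cite{TV} classify the singularities that $\Theta$-semistable curves can have down to slope $9$. At the other end, Bakker and Grushevsky \cite{BG} recently used the asymptotics of Weil--Petersson volumes to show that the slope of $\M_g$ has order $(\log g)^{-2}$. Thus $D(s)$ is big for every $s>0$ and large $g$.

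We use the same asymptotics. But a lower bound on the number of sections is not enough for our purpose, since the stratum $\M_{h,n}$ is seen by only about a fraction $g^{-(2h-2+n)}$ of them. We must show that the obstructions to extension are smaller than any power of $1/g$.

\subsection{Notation}
We work over $\C$. Line bundles live on stacks, $\delta$ is the total boundary, and $d:=3g-3$. We put
\[
\kappa:=12\lambda+\psi-\delta,\qquad L_t:=\kappa+t(\psi-\delta)=(1+t)\,D\big(\tfrac{12}{1+t}\big).
\]
Recall that $D(s)$ is ample for $s>11$, and that $D(11)$, $\psi_i$, and $\kappa-\psi_i$ are nef \cite{CH,ACG}. The integer $k$ is always taken sufficiently large and divisible \emph{after} $g$ and $t$ are chosen. Constants $C$, and those implicit in $\asymp$, are independent of $g$ and $k$. We write $\vol(L):=\lim h^0(kL)/k^{\dim}$ and $v_{g,n}:=\vol(\Mb_{g,n},\kappa)$. For fixed $n$,
\begin{equation}\label{E:MZ}
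(2\pi^2)^{3g-3+n}\,v_{g,n}\asymp g^{-1/2}(4\pi^2)^{2g-3+n}(2g-3+n)!
\end{equation}
by \cite[Theorem 1.2]{MZ}. The left side is the Weil--Petersson volume $V_{g,n}$. By \cite[Lemma 3.2]{Mir2}, we have $V_{g-1,n+4}\le V_{g,n+2}$, and replacing cusps by geodesic boundaries of lengths $\ell_i$ multiplies the volume by at most $\exp(\sum\ell_i/2)$.

\subsection{Outline of paper}
In Section \ref{S:Boundary}, we filter the functions on $\Mb_g$ by their vanishing along boundary strata, and use the Virasoro algebra to show that there is no obstruction to extending sections to the formal neighborhood of a stratum. In Section \ref{S:Estimate}, we construct a singular metric from geodesic length functions, and use holomorphic Morse inequalities to show that the global obstructions are negligible. In Section \ref{S:Main}, we conclude that almost all Taylor coefficients along a stratum come from global sections, and deduce the exact statements above.

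\section{Geometry of the boundary of $\Mb_g$}\label{S:Boundary}

\subsection{Pieces and their ideals}

\begin{definition}
A \emph{piece} of a stable curve is a nonempty union $Y$ of irreducible components and nodes. Let $\chi(Y)$ be the degree of the dualizing sheaf on the components contained in $Y$, and let $a(Y)$ be the number of isolated points of $Y$. Let $\partial Y$ be the set of nodes in $Y$ which lie on a component not contained in $Y$. The \emph{level} of $Y$ is $|Y|:=4\chi(Y)+a(Y)$. We say that $Y$ is \emph{$J$-bounded} if $\chi(Y),a(Y)\le J$.
\end{definition}

A component of degree $\chi$ carries at most $\chi+2\le3\chi$ nodes. Hence
\begin{equation}\label{E:Pieces}
Y\subsetneq Y'\ \Rightarrow\ |Y|<|Y'|,\qquad\qquad \partial(Y\cup Y')\subset\partial Y\cup\partial Y'.
\end{equation}

Near a stable curve, the branches of $\delta$ have equations $q_e$ indexed by the nodes. By a \emph{monomial ideal} we mean one generated by monomials $q^\nu$ in these. Fix positive integers $M_1,M_2,\ldots$ with $M_{i+1}\ge2M_i$, and write $\nu(\partial Y):=\sum_{e\in\partial Y}\nu_e$. For $2g-2>J$, we define an ideal sheaf on $\Mb_g$ by
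\[
\I^{j,J}_a:=\big(q^\nu:\ \nu(\partial Y)\ge aM_{|Y|}\text{ for all $J$-bounded $Y$ with }|Y|\ge j\big).
\]

Each component of the stack of stable curves with a piece $Y$ of level $j$ is the quotient of some $Z=F\times B$ by a finite group. Here we normalize along $\partial Y$, the stack $F$ parametrizes the components in $Y$, and $B$ parametrizes the rest. Both are products of stacks of stable pointed curves, and $F$ may be a point. The gluing map $Z\to\Mb_g$ is unramified. We denote its formal neighborhood by $\widehat Z$, and the ideal $(q_e:e\in\partial Y)$ by $I$.

\begin{lemma}\label{L:CRT}
If $J\ge2j$, then a section of $\I^{j+1,J}_a/\I^{j,J}_a$ is the same as a collection, indexed by the $Z$ of level $j$, of invariant sections of the image of $\I^{j+1,J}_a$ in $\OO_{\widehat Z}/I^{aM_j}$.
\end{lemma}
\begin{proof}
It suffices to see that a monomial in $\I^{j+1,J}_a$ violates the condition of at most one piece of level $j$. If it violated those of $Y\neq Y'$, then $\nu(\partial(Y\cup Y'))<2aM_j\le aM_{j+1}$. But $Y\cup Y'$ is $J$-bounded and has level greater than $j$.
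\end{proof}

\subsection{Splitting the formal neighborhood}
Let $L:=k\kappa$. Let $Z$ be as above, with glued nodes $1,\ldots,n$ and cotangent lines $\psi_i,\psi_i'$. The graded pieces of $L|_{\widehat Z}$ are the line bundles
\[
L^\nu:=L|_Z+\textstyle\sum_i\nu_i(\psi_i+\psi_i'),\qquad\nu\in\N^n.
\]
The next proposition is an algebraic form of the decomposition of a correlation function into conformal blocks \cite{BPZ,FS}.

\begin{proposition}\label{P:Splitting}
There is an isomorphism of sheaves of vector spaces
\[
\Pi=(\Pi_\nu):L|_{\widehat Z}\rightarrow\textstyle\prod_{\nu}L^\nu
\]
which induces the identity on graded pieces and carries every monomial ideal onto the product of its graded pieces. It is equivariant for the finite group acting on $Z$.
\end{proposition}
\begin{proof}
It suffices to construct maps $\Pi_\nu$ such that
\begin{enumerate}
\item[(a)] $\Pi_\nu$ kills each $q_i^{\nu_i+1}L$, and gives the leading coefficient on $q^\nu L$;
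\item[(b)] $\Pi_\nu$ preserves divisibility by monomials in the equations of the other nodes.
\end{enumerate}
Equivariance is then obtained by averaging.

Let $\widetilde Z\to Z$ be the torsor of formal coordinates $z_i,z_i'$ at the $2n$ marked points. Let $\mathscr V$ be the sheaf on $Z$ of sections of $12k\lambda-k\delta$ over $\widetilde Z$. We use Virasoro uniformization \cite{ADKP,BS}; see \cite[Theorems 2.1 and 6.2]{DGT} for stable curves. At each marked point, $\C((z))\partial_z$ acts on $\widetilde Z$ by regluing the formal disc. This action extends the action by changes of coordinate, is tangent to every branch of the boundary, and lifts to an action of the Virasoro algebra on $\lambda$ with central charge $2$. Thus $\mathscr V$ carries $2n$ commuting Virasoro actions of central charge $c=24k>25$. Since changes of coordinate act algebraically, every vector generates a module in category $\mathcal O$. The sections of $L^\nu$ are exactly the vectors which, for every $i$, are primary of weight $k+\nu_i$ at both points over the $i$th node.

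By the Kac determinant formula, for $c>25$ a simple module of weight $p'$ can occur in a Verma module of weight $p\neq p'$ only if $p,p'\le(c-1)/24$. Since $k+\nu_i>(c-1)/24$, the Verma module of weight $k+\nu_i$ is simple, and is the only simple object in its block \cite{DGK,IK}. Projecting to that block and then to the weight space gives a functorial retraction onto the primary vectors of weight $k+\nu_i$. Composing these $2n$ retractions, we obtain a retraction $P_\nu:\mathscr V\to L^\nu$. By functoriality, it preserves orders of vanishing along boundary branches.

Now put $A:=\C[q]/(q_1^{\nu_1+1},\ldots,q_n^{\nu_n+1})$. The equations $z_iz_i'=q_i$ define a family $\mathcal C$ of stable curves over $\widetilde Z\times\Spec A$, hence a map $\rho$ to $\widehat Z$. Let $\mathcal C'$ be the unglued curve, with divisor of marked points $\Sigma$. If $l>\max\nu_i$, then $\OO_{\mathcal C'}(-l\Sigma)\otimes A$ is a subsheaf of $\OO_{\mathcal C}$. The quotient is free over the base, with basis $1,z_i^p,z_i'^{\,p}$ $(0<p<l)$ at the $i$th node. Taking determinants of cohomology gives $\rho^*\lambda\simeq\lambda\otimes A$, extending the usual isomorphism at $q=0$. The family is constant in $q$ near the other nodes. So, after dividing by $(q_1\cdots q_n)^k$, a local section $f$ of $L$ has an expansion $\rho^*f=\sum q^\mu f_\mu$ with $f_\mu\in\mathscr V$. The map $\Pi_\nu f:=P_\nu f_\nu$ satisfies (a) and (b).
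\end{proof}

\subsection{Removing one level}
Fix a rational number $t\in(0,M_1]$ and put $\D:=\OO(-kt\delta)$, so that $L\otimes\D=kL_t$ on $\Mb_g$.

\begin{lemma}\label{L:Step}
Let $J\ge2j$ and $a\ge k$. There is a linear map
\[
H^0\big(L\otimes(\D+\I_a^{j+1,J+j})\big)\rightarrow H^0\big(L\otimes\I_a^{j+1,J}/\I_a^{j,J}\big),\qquad f\mapsto\zeta,
\]
such that $f\equiv\zeta$ modulo $\D+\I_a^{j,J}$.
\end{lemma}
\begin{proof}
Fix $Z=F\times B$ of level $j$, with piece $Y$, and fix $\nu$ with $|\nu|<aM_j$. The conditions imposed by the $(J+j)$-bounded pieces $Y'\supsetneq Y$ involve only $\nu$ and the nodes of the curve parametrized by $B$. They define a monomial ideal $\mathfrak b_\nu$ on $B$, which has three properties.
\begin{enumerate}
\item[(i)] The graded piece of $\I_a^{j+1,J+j}$ in degree $\nu$ is contained in $\mathfrak b_\nu\OO_Z$.
\item[(ii)] The graded piece of $\I_a^{j+1,J}$ in degree $\nu$ contains $\mathfrak b_\nu\OO_Z$.
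\item[(iii)] $\mathfrak b_\nu\subset\OO_B(-kt\delta)$.
\end{enumerate}
Property (i) is clear. For (ii), let $Y'\not\supset Y$ be $J$-bounded of level greater than $j$. By \eqref{E:Pieces}, the condition for $Y\cup Y'$ forces total order at least $aM_{|Y'|+1}-aM_j\ge aM_{|Y'|}$ along $\partial Y'$. For (iii), take $Y'$ to be the union of $Y$ and one node.

We have $H^0(Z,L^\nu)=H^0(F,L^\nu)\otimes H^0(B,L^\nu)$, where $L^\nu$ also denotes its two factors. Let $V\subset H^0(F,L^\nu)$ consist of the sections vanishing on $kt\delta$ if all $\nu_i\ge kt$, and let $V=0$ otherwise. Choose a complement $V'$, and decompose $\Pi_\nu f=\eta_\nu+\zeta_\nu$ according to $V\oplus V'$. By Proposition \ref{P:Splitting} and (i), the image of $\Pi_\nu f$ in $H^0(F,L^\nu)\otimes H^0(B,L^\nu/\mathfrak b_\nu L^\nu)$ has first factor in $V$. Therefore $\zeta_\nu\in V'\otimes H^0(B,\mathfrak b_\nu L^\nu)$. By (iii), $\Pi_\nu f$ vanishes to order $kt$ along the boundary of $B$, so $\eta_\nu$ lies in the graded piece of $\D$.

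By (ii), $\Pi^{-1}((\zeta_\nu)_\nu)$ is a section of $L\otimes\I_a^{j+1,J}$ on $\widehat Z$, and it is congruent to $f$ modulo $\D+I^{aM_j}$. We average it over the finite group and apply Lemma \ref{L:CRT}. The required congruence follows because sums and intersections of monomial ideals distribute.
\end{proof}

\section{Cohomology estimates on $\Mb_g$}\label{S:Estimate}

In this section, we prove the following theorem.

\begin{theorem}\label{T:Vanishing}
For each $N$ there is an increasing function $\Lambda$ with the following property. Suppose $M_{i+1}\ge\Lambda(M_i)$ for $i<N$, and $1\le j\le5J\le N$. Then for large $g$, the map
\[
H^1\big(\Mb_g,k\kappa\otimes\I_{2k}^{j,J}\big)\rightarrow H^1\big(\Mb_g,k\kappa\otimes\I_{k}^{j,J}\big)
\]
has rank at most $g^{3-J/4}v_gk^d$.
\end{theorem}

\subsection{Geodesic length functions}
Let $\omega$ be the Weil--Petersson form, scaled so that it is the curvature of a continuous metric on $\kappa$ over $\Mb_g$ \cite{Wol85}. On a harmonic Beltrami differential $\mu$, it takes the value $\int|\mu|^2$, for a suitable constant multiple of hyperbolic area. For a simple closed geodesic $\gamma$ of length $\ell_\gamma$, put
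\[
u_\gamma:=-2\pi^2/\ell_\gamma,\qquad \Xi_\gamma:=\ell_\gamma^3\,du_\gamma\wedge d^cu_\gamma.
\]
If $\gamma$ is pinched to a node $e$, then $u_\gamma=\log|q_e|+O(1)$ \cite{Wol90}. Let $A_\gamma$ be the annular cover associated to $\gamma$, and let $r$ be the signed distance from its core. We use the collar lemma and Bers' theorem freely \cite{Buser}.

\begin{lemma}\label{L:Length}
\begin{enumerate}
\item[]
\item $\Xi_\gamma(\mu)\le C_0\int_{\{0\le r\le1\}}|\mu|^2$, where $C_0$ is an absolute constant.
\item $dd^cu_\gamma\ge0$. If $\ell_\gamma\le R$, its trace with respect to $\omega$ is at most $C(R)$.
\item If $\beta\ne\gamma$ are cuffs of a pair of pants whose cuffs have length at most $R$, and $\ell_\gamma\ge1/R$, then $\Xi_\gamma\le C(R)\,dd^cu_\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\ell=\ell_\gamma$. Gardiner's formula, and Wolf's formula \cite[Theorem 1.1]{Wolf} for the Hessian applied to $\mu$ and $i\mu$, give
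\[
\partial\ell(\mu)=\tfrac12\int_\gamma\mu,\qquad
\partial\bar\partial\ell(\mu)=\int_\gamma(2-\Delta)^{-1}|\mu|^2+\tfrac14\int_\gamma\bar\mu\,(1-\partial_x^2)^{-1}\mu,
\]
where $x$ is arc length. The first term of $\partial\bar\partial\ell$ equals $\int_{A_\gamma}G(r)|\mu|^2$, where $G\asymp e^{-2|r|}$ and $\Delta G=2G$ off the core. Both terms are diagonal in the Fourier expansion of $\mu$ on $A_\gamma$. Write $\mu=\mu_0+\mu'$, where $\mu_0$ is the rotation-invariant term, so that $|\mu_0|=b\sech^2r$ for some $b\ge0$. Then $\Xi_\gamma(\mu)$ is a constant times $\ell b^2$, which proves (1).

Since $(2-\Delta)\sech^2r=4\sech^4r$, the term $\mu_0$ contributes $\ell b^2/2=2|\partial\ell|^2/\ell$ to $\partial\bar\partial\ell$. It therefore contributes nothing to $\partial\bar\partial(-1/\ell)$. Bounding $\int_\gamma|\mu'|^2$ by the mean value inequality, we get
\begin{equation}\label{E:Levi}
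dd^cu_\gamma(\mu)\asymp\ell^{-2}\int_{A_\gamma}e^{-2|r|}|\mu'|^2.
\end{equation}

To bound the trace, call a geodesic short if it is too short to be crossed by a geodesic of length at most $R$. Take its collar to be bounded by circles of length $1$. If $\gamma$ is short, its collar contributes at most $C\int_{\rm collar}|\mu|^2$ to \eqref{E:Levi}, because nonconstant Fourier modes decay exponentially in the conformal distance from the ends. Elsewhere we replace $\mu'$ by $\mu$ and push forward to the surface. The result is at most $C\int E|\mu|^2$, where $E$ is a sum of translates of $\ell^{-2}G$ and $\int E\le C$.

Cover the surface, with bounded overlap, by these collars and by embedded discs of a fixed radius. For each such set $U$, the form $\int_U|\mu|^2$ has bounded trace, as one sees by expanding in a Laurent or Taylor series on a larger collar or disc. On a disc, $E$ is bounded by a constant times its integral over a fixed neighborhood. On a collar, $E$ is subharmonic, and so is bounded by its values at the ends. Thus $\sum_U\sup_UE\le C$, and (2) follows.

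For (3), decompose $\mu$ on $A_\beta$ and work in the universal cover. Let $p\in\gamma$ be the foot of the seam from $\beta$. The hexagon formula gives $\ell_\beta e^{r(p)}\asymp1$. Some translate $p'$ of $p$ by a power of $\gamma$ lies at bounded distance from $p$ and satisfies $r(p')\ge r(p)+4$. Now $\mu$ has the same $L^2$-norm on the unit balls about $p$ and $p'$, while the norm of $\mu_0$ drops by a factor of at least $2$. Hence the norm of $\mu_0$ on the first ball is at most twice the sum of the norms of $\mu'$ on the two balls. It follows that $\int_U|\mu|^2\le C\int_U|\mu'|^2$ on a ball $U$ of bounded radius containing the unit neighborhood of $[p,p']$. The map $U\to A_\beta$ has bounded multiplicity, so (3) follows from (1) and \eqref{E:Levi}.
\end{proof}

\subsection{Construction of a singular metric}
A \emph{piece} of a hyperbolic surface is a nonempty union $Y$ of a subsurface with geodesic boundary and of further disjoint simple closed geodesics. We let $\chi(Y)$ be its area divided by $2\pi$, $a(Y)$ the number of isolated geodesics, and $\partial Y$ its topological boundary. Levels and boundedness are defined as before. Let $P$ be the set of nonnegative weights $\nu=(\nu_\gamma)$, on \emph{all} simple closed curves, such that
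\[
\nu(\partial Y)\ge M_{|Y|}\quad\text{for all $J$-bounded pieces $Y$ with }|Y|\ge j.
\]
Put $\e:=1/(C_0N)$ and $\Phi(v):=-\e/v$ for $v<0$, and define
\[
H(v):=\max_{\nu\in P}\sum_\gamma\big(\nu_\gamma v_\gamma+2\sqrt{\e\nu_\gamma}-\Phi(v_\gamma)\big).
\]
Each summand is strictly concave in $\nu_\gamma$, and attains its maximum $0$ at $\nu_\gamma=\Phi'(v_\gamma)=\e/v_\gamma^2$. So the maximizer $\nu^*$ satisfies
\[
\Phi'(v_\gamma)\le\nu^*_\gamma\le\max(\Phi'(v_\gamma),M_N).
\]

Let $\theta_\gamma$ be uniformly distributed on $\{1+i/g^2:1\le i\le g^2\}$, and let $\tau_\gamma$ have a fixed smooth density $\varrho$ supported in $[0,\frac12\sqrt{\e/M_N}]$, all these variables being independent. We define an invariant function on Teichm\"uller space as the expectation
\[
w:=\mathbb{E}\,H(v),\qquad v_\gamma:=\theta_\gamma u_\gamma-\tau_\gamma.
\]
If $\Phi'(v_\gamma)\le M_i$, then $\ell_\gamma\le R_i:=8\pi^2\sqrt{M_i/\e}$. So only the curves of length at most $R_N$ matter. If $\mathcal K$ is a finite set containing them, then
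\begin{equation}\label{E:w}
w=\Psi\big((u_\gamma)_{\gamma\in\mathcal K}\big)-\sum_{\gamma\in\mathcal K}\mathbb{E}\,\Phi(v_\gamma),
\end{equation}
where $\Psi$ is smooth and convex. The partial derivatives of $\Psi$ are bounded as long as the lengths in $\mathcal K$ are bounded.

Choose $R\ge R_N$ so that every subsurface with $\chi=J$ and boundary lengths at most $R_N$ has a pants decomposition with cuffs of length at most $R$. Let $\mathcal E\subset\mathcal M_g$ be the closed set of surfaces containing $J$ pairs of pants with disjoint interiors and with cuffs of length at most $R$.

\begin{proposition}\label{P:Positive}
If each $M_{i+1}$ is large enough in terms of $M_i$ and $N$, then $\omega+dd^cw\ge0$ outside $\mathcal E$.
\end{proposition}
\begin{proof}
Fix $\theta$, $\tau$, and a surface outside $\mathcal E$. Call $\gamma$ \emph{tight} if $\gamma\subset\partial Y$ for a piece $Y$ whose constraint is an equality at $\nu^*$. For each tight curve, choose such a $Y$ and a side of $\gamma$ outside $Y$, and call $i=|Y|$ the level of $\gamma$. All curves in $\partial Y$ have length at most $R_i$.

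At nearby surfaces, keep $\nu_\gamma=\nu_\gamma^*$ for tight curves and take $\nu_\gamma=\Phi'(v_\gamma)$ for the others. These weights lie in $P$. They give a smooth function which touches $H(v)$ from below, and whose Levi form is at least
\[
\sum_{\gamma\text{ tight}}\Big(\big(\nu^*_\gamma-\Phi'(v_\gamma)\big)\,dd^cu_\gamma-\e\,\Xi_\gamma\Big).
\]
It suffices to show that this is at least $-\omega$. Call a tight curve of level $i$ \emph{loose} if its half-collar of width $R_i+3$ on the chosen side is embedded.

\smallskip
\noindent\textbf{Case I: loose curves.}
We claim that distinct loose curves of level $i$ have disjoint half-collars of width $1$. Otherwise, lifts of the two chosen sides are half-planes with a common point within distance $1$ of both boundaries. If the boundary of one half-plane met the other, it would contain a segment along which the depth in that half-plane increases from at most $2$ to $R_i+3$. This segment embeds in the surface, which is impossible for a geodesic of length at most $R_i$. So the half-planes coincide, proving the claim. By Lemma \ref{L:Length}(1), the terms $\e\,\Xi_\gamma$ for loose curves have sum at most $\e C_0N\omega=\omega$.

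\smallskip
\noindent\textbf{Case II: the remaining curves.}
Write $C_i$ for constants depending only on $M_i$ and $N$. If $\gamma$ has level $i$ and is not loose, then $\ell_\gamma\ge1/C_i$. Widen its half-collar until it meets itself or $Y$. We obtain an arc which determines a pair of pants $Q$, with interior outside $Y$, having $\gamma$ as a cuff and all cuffs of length at most $C_i$. Since the surface is not in $\mathcal E$, we have $\chi(Y)<J$. Thus $Y\cup Q$ is $J$-bounded of level greater than $i$, and some cuff $\beta\neq\gamma$ of $Q$ has $\nu^*_\beta\ge(M_{i+1}-M_i)/2$. On the other hand, $\Phi'(v_\beta)\le C_i$.

A given $\beta$ arises from at most $C_i$ curves $\gamma$ of level $i$, since they have bounded length and pass within bounded distance of its collar. By Lemma \ref{L:Length}(3), if $M_{i+1}$ is large, their terms $\e\,\Xi_\gamma$ are absorbed by $\frac1N(\nu_\beta^*-\Phi'(v_\beta))\,dd^cu_\beta$. Summing over $i$ completes the proof.
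\end{proof}

\subsection{The exceptional set}
For a stable graph $\Gamma$ of genus $g$, let $l(\Gamma)\ge1$ be the number of edges, $p(\Gamma)$ the number of vertices of type $(0,3)$, and $v_\Gamma$ the product of the volumes $v_{g_i,n_i}$ of the vertices.

\begin{lemma}\label{L:Graphs}
For each constant $A$ and all large $g$,
\[
\sum_\Gamma\big(A\log(l(\Gamma)+1)\big)^{l(\Gamma)}\,g^{p(\Gamma)/4}\,\frac{v_\Gamma}{|\Aut\Gamma|}\le g^2v_g.
\]
\end{lemma}
\begin{proof}
Put $\chi=2g-2$ and $\chi_i=2g_i-2+n_i$. By \eqref{E:MZ} and the inequalities following it,
\[
v_\Gamma/v_g\le C^l\sqrt g\,\textstyle\prod(\chi_i-1)!/(\chi-1)!.
\]
An ordered list of $b$ pairs $(\chi_i,n_i)$ contributes at most $(2l-1)!!/(b!\prod n_i!)$ to the count of graphs weighted by $1/|\Aut\Gamma|$. Here $2l=\sum n_i$ and $n_i\le\chi_i+2$. By Stirling's formula,
\[
(2l-1)!!\,\big(CA\log(l+1)\big)^l\le C\int_1^{3\sqrt g}y^{2l}e^{-x^2/2}\,dx,\qquad y:=A'x\log(x+2),
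\]
for some constant $A'\ge1$. So the sum, divided by $v_g$, is at most
\[
C\sqrt g\int_1^{3\sqrt g}e^{-x^2/2}\sum_b\frac1{b!}\sum_{\chi_1+\cdots+\chi_b=\chi}\frac{\prod a_{\chi_i}}{(\chi-1)!}\,dx,
\]
where $a_m:=(m-1)!\sum_{i\le m+2}y^i/i!$, multiplied by $g^{1/4}$ when $m=1$.

Set aside one largest part $\chi_i$. This replaces $b!$ by $(b-1)!$. Call each remaining part $m$ small if $m\le g^{2/3}$, and large otherwise. We use $a_m\le g^{1/4}(m-1)!\,e^y$ for the largest part and the large parts. Together with the inequalities $m!/(m-i)!\ge(m/e)^i$ and $\binom{m+i}{i}\ge2^i$ for $i\le m$, this bounds the double sum by
\[
\chi\,g^{1/4}e^y\exp\Big(\sum_{m\text{ small}}a_m\Big(\frac e{\chi-1}\Big)^m+\sum_{m\text{ large}}2^{-m}g^{1/4}e^y\Big).
\]
Since $y\le C\sqrt g\log g$, the sum over large parts is at most $1$. For small parts, $a_m\le(m+3)y^2g^{2m/3}$, multiplied by $g^{1/4}$ when $m=1$. So the sum over small parts is at most $Cy^2g^{-1/12}\le x^2/4$. The integral of $e^{y-x^2/4}$ converges, and the total is at most $Cg^{7/4}$.
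\end{proof}

\begin{proposition}\label{P:Exceptional}
For large $g$, we have $\frac1{d!}\int_{\mathcal E}|(\omega+dd^cw)^d|\le g^{2-J/4}v_g$.
\end{proposition}
\begin{proof}
For a surface in $\mathcal E$, extend the cuffs of its $J$ pairs of pants to a multicurve $\Gamma$ which is maximal among those with lengths at most $2R$. Let $l$ be the number of curves in $\Gamma$. Every simple closed geodesic of length at most $2R$ belongs to $\Gamma$ or crosses it. So the set $\mathcal K$ of these geodesics has at most $Cl$ elements. Fix $\e_0$ so small that every geodesic shorter than $\e_0$ belongs to $\Gamma$, and let $S\subset\Gamma$ consist of the curves shorter than $\e_l:=\e_0/l$.

\smallskip
\noindent\textbf{Step 1: a pointwise bound.}
The unit neighborhoods of the curves in $\mathcal K$ overlap with bounded multiplicity, so $\sum_{\mathcal K}\Xi_\gamma\le C\omega$ by Lemma \ref{L:Length}(1). In \eqref{E:w}, the terms of $dd^cw$ which do not involve the Hessian $\Psi''$ are bounded multiples of the forms $dd^cu_\gamma$ and $\Xi_\gamma$. Their total trace is at most $Cl$. Hence
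\[
\big|(\omega+dd^cw)^d\big|\le C^l\det\big(1+\ell^{-3/2}\Psi''\ell^{-3/2}\big)\,\omega^d,
\]
where $\ell$ is the diagonal matrix of lengths.

If $\gamma\notin S$, then $|u_\gamma|\le Cg$, so the density of $v_\gamma$ is at most $C/|u_\gamma|$. Since $\Psi$ is the average of a convex function of $v$ with bounded partial derivatives, it follows that $\Psi''_{\gamma\gamma}\le C\ell_\gamma$. By the Hadamard--Fischer inequality, the determinant is at most
\[
C^l\,\mathcal J\prod_{\gamma\in\Gamma\setminus S}(1+\ell_\gamma^{-2}),\qquad\mathcal J:=\det\big(1+\ell^{-3/2}\Psi''\ell^{-3/2}\big)_{S\times S}.
\]

\smallskip
\noindent\textbf{Step 2: integration along slices.}
Let $\mathcal Q$ be a system of pairs of pants, with interiors disjoint from each other and from $\Gamma$, which covers both sides of each curve in $S$. A \emph{slice} is a family of surfaces in which the lengths in $S$ vary in $(0,\e_l)$, while all other Fenchel--Nielsen lengths and twist angles, for a pants decomposition containing $\Gamma$ and $\mathcal Q$, are fixed.

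\begin{claim}
The integral of $\mathcal J\prod_S\ell_\gamma\,d\ell_\gamma$, over the part of a slice on which $\Gamma$ is maximal, is at most $C^l$.
\end{claim}

First we show that the other lengths hardly vary. By \cite[Theorem 2.1]{BMMS}, a pair of pants with a cuff of length $x\le\frac12$ embeds $(1+2x^2)$-quasiconformally in the pair of pants in which this cuff is a cusp. This holds whatever the other two lengths are. The embedding respects the boundary parametrizations, and omits only a horoball of area $O(x)$. So the complement of $S$ embeds almost conformally in a cusped surface which is constant along the slice. Geodesics of bounded length outside $S$ stay at distance at least $\log l-C$ from $S$ and from the omitted horoballs. By the Schwarz lemma and the quasi-invariance of lengths, their lengths vary by a factor $1+O(1/l)$ along the slice. For small $\e_0$ this factor is less than $2$, so we may use in \eqref{E:w} the set $\mathcal K$ of a single surface of the slice.

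Now freeze the variables $u_\gamma$, $\gamma\in\mathcal K\setminus\Gamma$, at this surface. In these variables, replace $\varrho$ by its supremum over translates of size $O(1/l)$. This increases the total mass by a factor $(1+C/l)^{Cl}\le C$. We obtain a convex function $\widetilde\Psi$ of $(u_\gamma)_{\gamma\in S}$, with bounded partial derivatives, such that $\Psi''_{S\times S}\le\widetilde\Psi''$ on the slice. The integral in the claim is then at most $C^l$ times the integral, with respect to $\prod_S du_\gamma$, of the Hessian determinant of $\widetilde\Psi+\sum_S\ell_\gamma$. The latter integral is the volume of the image of a bounded gradient map. This proves the claim.

\smallskip
\noindent\textbf{Step 3: summation.}
The McShane--Mirzakhani identity \cite{Mir1} assigns positive weights, with sum $1$, to the pairs of pants adjacent to a given boundary geodesic of a bordered surface. A weight depends only on the three cuff lengths, and changes by a bounded factor when they change by at most $1$. Applying the identity successively to the sides of the curves in $S$, we obtain an equivariant partition of unity indexed by systems $\mathcal Q$. Its members vary by a factor at most $C^l$ along their own slices.

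Unfolding by this partition, applying the claim, and folding again, we may replace $\mathcal J$ by $C^l\e_l^{-2|S|}$. By Mirzakhani's integration formula \cite{Mir1}, the multicurves of type $\Gamma$ then contribute at most
\[
C^l\,\frac{v_\Gamma}{|\Aut\Gamma|}\Big(\int_0^{2R}\big(1+\max(x,\e_l)^{-2}\big)\,x\,dx\Big)^l\le\big(C\log(l+1)\big)^l\frac{v_\Gamma}{|\Aut\Gamma|}.
\]
Since $p(\Gamma)\ge J$, the proposition follows from Lemma \ref{L:Graphs}.
\end{proof}

\subsection{Morse inequalities}

\begin{proof}[Proof of Theorem \ref{T:Vanishing}]
Near a stable curve, the geodesics which are not pinched have lengths bounded below, and we may give them weight at least $M_N$ at bounded cost. Thus
\[
w=\mathbb{E}\max_\nu\sum_e\theta_e\nu_e\log|q_e|+O(1),
\]
where $\nu$ ranges over the real polyhedron defining $\I_1^{j,J}$. So $w$ has the singularities of a rational power of a monomial ideal. Since $1\le\theta_e\le2$, the ideal $\mathscr A_k$ of functions which are $O(e^{kw})$ satisfies $\I_{2k}^{j,J}\subset\mathscr A_k\subset\I_k^{j,J}$. It therefore suffices to bound $h^1(k\kappa\otimes\mathscr A_k)$.

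On the normalized blow-up, $\mathscr A_k$ is the direct image of $\OO(-kE)$ for a $\mathbb{Q}$-divisor $E$. By the Leray sequence, it suffices to bound $h^1(k(\kappa-E))$. For this we may pass to a smooth projective generically finite cover, since asymptotic cohomology and curvature integrals are both multiplied by the degree \cite[Proposition 2.9]{Kur}. The form $\Theta:=\omega+dd^cw$ is the curvature of a bounded metric on $\kappa-E$. Let $U_q$ be the set where it is nondegenerate with $q$ negative eigenvalues. We claim that Demailly's inequalities \cite{Dem} hold:
\begin{equation}\label{E:Morse}
h^1\le\frac{k^d}{d!}\int_{U_1}|\Theta^d|+o(k^d),\qquad h^0\ge\frac{k^d}{d!}\int_{U_0\cup U_1}\Theta^d-o(k^d).
\end{equation}

To see this, note that $dd^cw\ge-C\omega$ by \eqref{E:w} and Lemma \ref{L:Length}. So $\Theta=\Theta_1-\Theta_2$, where the $\Theta_i$ are positive currents with bounded potentials, smooth over $\mathcal M_g$. Such a potential is a decreasing limit of smooth ones, with arbitrarily small loss of positivity \cite{BK}, and the convergence is uniform on compact subsets of $\mathcal M_g$. Taking a regularized maximum with the original potential plus a small cutoff function, we can arrange that the smooth forms $\Theta_i'$ equal $\Theta_i$ on any given compact set. Up to the small loss, $|(\Theta_1'-\Theta_2')^d|\le(\Theta_1'+\Theta_2')^d$. The mass of the right side outside the compact set tends to zero as that set grows, because bounded potentials put no mass on the boundary. So \eqref{E:Morse} follows from the smooth case.

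By Proposition \ref{P:Positive}, $U_1\subset\mathcal E$. The theorem now follows from Proposition \ref{P:Exceptional}.
\end{proof}

The same metric gives the lower bound on volumes that we need. The bigness of $\kappa-M\delta$ on $\M_g$ is due to Bakker and Grushevsky \cite{BG}.

\begin{proposition}\label{P:Volume}
Given $M>0$ and $n\ge0$, there is $\eta>0$ such that $\vol(\Mb_{g,n},\kappa-M\delta)\ge\eta\,v_{g,n}$ for large $g$.
\end{proposition}
\begin{proof}
For $n=0$, take $j=1$, $J=12$, and $M_1\ge M$, so that $\mathscr A_k\subset\OO(-kM\delta)$. We have $\Theta=\omega$ where the systole exceeds $R$. The proportion of the volume occupied by this set has a positive limit \cite[Theorem 4.1]{MP}. Now apply \eqref{E:Morse} and Propositions \ref{P:Positive} and \ref{P:Exceptional}.

In general, let $\pi:\Mb_{g,n}\to\Mb_g$ be the forgetful map. Then $\kappa-\pi^*\kappa$ is the sum of the pull-backs of the nef classes $\psi_i$ on $\Mb_{g,i}$. By Fujita approximation,
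\[
\vol(\kappa-M\pi^*\delta)\ge(2g-2)^n\vol(\Mb_g,\kappa-M\delta)\ge\eta'\,v_{g,n}.
\]
It remains to impose vanishing to order $kM$ along the divisors of rational tails. The volumes of $\kappa+M\psi_i$ are volumes of spaces of bordered surfaces \cite{Mir1}, so this costs at most $Cv_{g,n-1}\le Cv_{g,n}/g$.
\end{proof}

\section{Proof of main results}\label{S:Main}

From now on, we set
\[
F:=\Mb_{h,n},\qquad B:=\Mb_{g-h-n+1,n},\qquad Z:=F\times B.
\]
The dimensions satisfy $d=d_F+n+d_B$, and the finite group acting on $Z$ is $S_n$.

\subsection{Extension of Taylor coefficients}

\begin{theorem}\label{T:Extension}
Given $T,A>0$, there is $M$ such that the following holds for all large $g$ and all rational $t\in(0,T]$. Consider the $S_n$-invariant tuples $(\zeta_\nu)_{|\nu|\le kn(T+1)}$ with
\[
\zeta_\nu\in H^0(F,L^\nu-kt\delta)\otimes H^0(B,L^\nu-kM\delta),
\]
where $\zeta_\nu=0$ unless all $\nu_i\ge kt$. Those of the form $(\Pi_\nu f)$, with $f\in H^0(\Mb_g,kL_t)$, form a subspace of codimension at most $g^{-A}v_gk^d$.
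\end{theorem}
\begin{proof}
The level of $Z$ is $j_0=4(2h-2+n)$. Choose $J_0\ge\max(2j_0,4A+16)$, and put $J_j:=J_0+jj_0$ and $N:=5J_{j_0+1}$. Choose the $M_i$ so that $M_1>n(T+1)$, and so that Theorem \ref{T:Vanishing} applies to each sequence $(2^jM_i)_i$ with $j\le j_0$. Put $a_j:=2^jk$ and $M:=2^{j_0+1}M_N$. By the cohomology sequence, Theorem \ref{T:Vanishing} gives the following statement.

\smallskip
\noindent$(*)$ Those sections of $L/\I^{j,J_j}_{a_{j+1}}L$ which are congruent to a global section of $L$ modulo $\I^{j,J_j}_{a_j}$ form a subspace of codimension at most $g^{-A-1}v_gk^d$.

\smallskip
Given a tuple, extend it by zero and put $\zeta:=\Pi^{-1}(\zeta_\nu)$. Any bounded piece strictly containing the piece of $Z$ has a boundary node on the curve parametrized by $B$. By the choice of $M$ and property (ii) in the proof of Lemma \ref{L:Step}, $\zeta$ lies in $\I^{j_0+1,J_{j_0}}_{a_{j_0+1}}$. It also lies in $\D$. Extend it by zero on the other strata of level $j_0$ (Lemma \ref{L:CRT}), and apply $(*)$. After passing to a subspace of tuples, we obtain a global section $f_{j_0}$ of $L$ with the prescribed coefficients, which lies in $\D+\I^{j_0,J_{j_0}}_{a_{j_0}}$.

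Suppose inductively that $f_{j+1}$ lies in $\D+\I^{j+1,J_{j+1}}_{a_{j+1}}$. Apply Lemma \ref{L:Step} and then $(*)$. After passing to a further subspace, we obtain a global section $f'$ of $L\otimes\I^{j+1,J_j}_{a_j}$ such that $f_j:=f_{j+1}-f'$ lies in $\D+\I^{j,J_j}_{a_j}$. Since $j+1\le j_0$, the section $f'$ vanishes to order at least $kM_{j_0}$ along $Z$. So $f_j$ still has the prescribed coefficients.

All choices can be made linearly. Finally, $f_1$ lies in $\D$, because a single node is a piece of level $1$. We have used $(*)$ exactly $j_0$ times, so the theorem follows.
\end{proof}

We restate this in terms of leading coefficients. Let $z$ be local coordinates on $B$ at a very general point $X$. Order the monomials $q^\alpha z^\beta$ first by $|\alpha|$, then by $\beta$ in the graded lexicographic order, and then by $\alpha$ lexicographically. A nonzero section of $kL_t$ has a least term $\phi\,q^\alpha z^\beta$ along $F\times\{X\}$, where
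\[
\phi\in V_\alpha:=H^0\big(F,kL_t+\textstyle\sum\alpha_i\psi_i\big).
\]
Here $\alpha_i=\nu_i-kt$. Let $V_{\alpha,\beta}\subset V_\alpha$ be the space of coefficients $\phi$ which occur, together with $0$. Let $\Sigma_k$ be the set of least exponents at $X$ of the nonzero elements of
\[
W_k:=H^0\big(B,k(1-\tfrac1g)\kappa-kM\delta\big)^{S_n}.
\]
Put $e_0:=2h+n-1$. Since $(1-\frac1g)^{d_B}$ is bounded below, Proposition \ref{P:Volume} and \eqref{E:MZ} give, for large $g$,
\begin{equation}\label{E:Sigma}
\#\Sigma_k=\dim W_k\ge g^{-e_0}v_gk^{d_B}.
\end{equation}

\begin{proposition}\label{P:Leading}
In the situation of Theorem \ref{T:Extension},
\[
\sum_{\alpha\in[0,k]^n}\ \sum_{\beta\in\Sigma_k}\dim\big(V_\alpha/V_{\alpha,\beta}\big)\le g^{-A}v_gk^d.
\]
\end{proposition}
\begin{proof}
By Fujita vanishing, for each $\alpha$ there is a section $b_\alpha$ of $\frac kg\kappa+\sum(kt+\alpha_i)\psi_i$ on $B$ which is nonzero at $X$ and vanishes at the other points of its $S_n$-orbit. Let $(w_\beta)_{\beta\in\Sigma_k}$ be a basis of $W_k$ with the indicated least exponents. Map $\oplus_{\alpha,\beta}V_\alpha$ to the space of tuples by sending $\phi$, in position $(\alpha,\beta)$, to $\sum_{\sigma\in S_n}\sigma(\phi\otimes b_\alpha w_\beta)$. The least term of this sum is a fixed nonzero multiple of $\phi\,q^\alpha z^\beta$. The preimage of the realizable tuples has codimension at most $g^{-A}v_gk^d$, and its graded pieces are contained in the spaces $V_{\alpha,\beta}$.
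\end{proof}

We will use the following observation twice. Near a general point, a finite-dimensional space of sections of a vector bundle on $B$ spans a subbundle. Since $X$ is very general, we obtain:

\smallskip
\noindent$(\dagger)$ A leading Taylor coefficient at $X$ of a section in such a space is the value at $X$ of another section in the same space.

\subsection{Augmented base loci}
The next lemma is a form of the differentiation argument of Ein, K\"uchle, and Lazarsfeld \cite{EKL}.

\begin{lemma}\label{L:Diff}
If a section $f$ of a line bundle $\mathcal L$ on $\Mb_g$ has multiplicity $r$ at $x$, then $x\notin\Bp(\mathcal L+r'\kappa)$ for every $r'>2r$.
\end{lemma}
\begin{proof}
We first show that $\mathscr T\otimes\OO(2\kappa)$ is nef, where $\mathscr T$ is the tangent bundle. The bundle $\Omega(\log\delta)=\pi_*\omega_\pi^2$ is nef \cite{Kol}, with determinant $\kappa+\lambda$. Taking $\wedge^{d-1}$ and using that $\kappa-\lambda$ is nef, we see that $\mathscr T(-\log\delta)\otimes\OO(2\kappa)$ is nef. Now restrict to a curve whose generic point lies in a given open stratum. Then $\mathscr T(-\log\delta)$ maps generically onto the tangent bundle of the stratum. The normal bundle is a sum of line bundles $-\psi_e-\psi_e'$, and $2\kappa-\psi_e-\psi_e'$ is nef. This proves the assertion.

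It follows that the bundle of differential operators of order at most $r$ from $\mathcal L$ to $\mathcal L+2r\kappa$ is nef. Applying these operators to $f$ gives a surjection onto $\mathfrak a\otimes(\mathcal L+2r\kappa)$, for an ideal $\mathfrak a$ which is trivial at $x$. So $\mathcal L+2r\kappa$, minus the exceptional divisor, is nef on the blow-up of $\mathfrak a$. Since $\kappa$ is ample, the lemma follows.
\end{proof}

\begin{proof}[Proof of Main Result (1)]
We may assume $s\le11$, so that $t:=12/s-1>0$. Since $i_X$ is finite, the right side is contained in the left side.

For the converse, choose $t'>t$ such that $\Bp(F,L_t)$ is the stable base locus of $L_{t'}$ on $F$. Put $t_1:=(1-\e)t'$, so that $L_{t_1}=(1-\e)L_{t'}+\e\kappa$. Here $\e>0$ is rational and so small that $t_1\ge(1+3(n+1)\e)\,t$.

Apply Proposition \ref{P:Leading} to $t_1$, with $A=e_0+1$. Consider only those $\alpha\in[0,\e k]^n$ which are divisible by a fixed integer $k_0$, chosen so that all $k_0\psi_i$ descend to the coarse space of $F$. By \eqref{E:Sigma}, one of the spaces $V_{\alpha,\beta}$ has codimension at most $Ck^{d_F}/g$ in $V_\alpha$.

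Let $\mathcal H$ be a very ample line bundle on the coarse space of $F$. A nonzero section of $j\mathcal H$ has multiplicity at most $Cj$ at every point of $F$. Take $j=\eta k$, where $\eta>0$ is small and independent of $g$. Then $Cj\le\e k$, and $\e k\kappa+\sum\alpha_i\psi_i-j\mathcal H$ is base point free. So for each $y\notin\Bp(F,L_t)$, the space $V_\alpha$ contains $\phi_0\cdot H^0(F,j\mathcal H)$ for some $\phi_0$ with $\phi_0(y)\ne0$. For large $g$, this subspace meets $V_{\alpha,\beta}$ nontrivially, by dimension.

Applying $(\dagger)$ to the leading forms of degree $|\alpha|$ along $Z$, we obtain a section of $kL_{t_1}$ of multiplicity at most $(n+1)\e k$ at $i_X(y)$. By Lemma \ref{L:Diff}, $i_X(y)$ is not in $\Bp(L_{t_1}+3(n+1)\e\kappa)$. This set contains $\Bp(L_t)$, by the choice of $\e$.
\end{proof}

\subsection{The embedding of $\M_{1,n}(m)$}
To extend every section, we need two more lemmas.

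\begin{lemma}\label{L:Seshadri}
For large $g$, the Seshadri constant of $\kappa$ at a very general point of $B$ is at least $1/(3g)$.
\end{lemma}
\begin{proof}
By semicontinuity, it suffices to treat a maximally degenerate curve $x\in B$ without automorphisms. One exists, since almost all large cubic graphs are asymmetric \cite{Bol}. Take an irreducible curve through $x$, and lift it to the product of stacks $\Mb_{g_i,n_i}$ whose interior contains its generic point. The branches of the boundary are coordinate hyperplanes at $x$. So the degree of the boundary of this product is at least the multiplicity of the curve at $x$. On each factor,
\[
(11+n_i)\kappa-\delta=12\,D(11)+\textstyle\sum_j(\kappa-\psi_j)
\]
is nef, and $11+n_i\le3g$.
\end{proof}

Assume now that $h=1$ and $n\ge2$, so that $i_X$ is generically an embedding into the locus without automorphisms. Write $x=(q,z)$ for the $d-n$ coordinates normal to $i_X(F)$. The next lemma uses the degeneration to initial forms which is familiar from the theory of Okounkov bodies \cite{And}.

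\begin{lemma}\label{L:Degeneration}
Let $\mathcal N$ be a line bundle on $\Mb_g$, and give the coordinates $x$ positive integral weights. Let $f_1,\ldots,f_l$ be sections of $r\mathcal N$ whose initial forms $\phi_ix^{v_i}$ define a generically finite map on $F\times\C^{d-n}$. Suppose that $\phi$ is a rational section of $(K+\mathcal N)|_F$, where $K$ is the canonical bundle of $\Mb_g$, and that
\[
\int_{F\times\C^{d-n}}\frac{|\phi\,x^v|^2}{\max_i|\phi_ix^{v_i}|^{2/r}}<\infty.
\]
Then $\phi\,x^v$ is the initial form of a global section of $K+\mathcal N$.
\end{lemma}
\begin{proof}
Trivialize $\mathcal N$ at the generic point of $i_X(F)$, so that sections become rational functions. Give the coordinate $\tau$ on $\mathbb{A}^1$ weight $1$. The weights define a divisor $E$ over $\M_g\times\mathbb{A}^1$ which is birational to $F\times\C^{d-n}$. Let $\tilde f_i$ be $f_i$ divided by $\tau$ to the weight of $x^{v_i}$, so that $\tilde f_i|_E=\phi_ix^{v_i}$.

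On a log resolution $\mathcal Y$ containing $E$, the $\tilde f_i$ generate $\OO(H)$, for a divisor $H$ not containing $E$. A rational top form $\eta$ is a section of $K_{\mathcal Y}+\lceil H/r\rceil$ iff $|\eta|^2/\max|\tilde f_i|^{2/r}$ is locally integrable, and similarly on $E$. So $\phi\,x^v$ is a section of $K_E+\lceil H/r\rceil|_E$. Since $H$ is nef and big over $\mathbb{A}^1$, Kawamata--Viehweg vanishing lifts it to a section $\eta$ of $K_{\mathcal Y}+E+\lceil H/r\rceil$.

Integrability over $\tau\ne0$ shows that $\eta=\sum\tau^j\eta_j\,d\tau$, with $\eta_j\in H^0(\Mb_g,K+\mathcal N)$. Terms with different $j$ cannot cancel along $E$, since they have different weighted degrees in $x$. So the residue $\phi\,x^v$ is the initial form of one of the $\eta_j$.
\end{proof}

\begin{proof}[Proof of Main Result (2)]
Put $F':=\Mb_{1,n}(m)$. By \cite{LP}, $F'$ is normal and Gorenstein, and $\Mb_{1,l+1}(l)$ has rational singularities for $l\le10$. The singularities of these stacks depend only on those of the curves they parametrize \cite[Lemma 2.1]{SmythII}. So $F'$ has canonical singularities. By \cite[Section 4]{SmythII}, the map $F\dashrightarrow F'$ is a birational contraction, $D(s)$ is ample on $F'$, and $D(s)$ exceeds its pull-back from $F'$ by a positive multiple of each exceptional divisor.

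Let $b\in[g^5,2g^5]$ be a multiple of a fixed, sufficiently divisible integer $k_0$. For large $g$, the section ring of $bD(s)$ on $F'$ is generated in degree one. So it suffices to prove that
\begin{equation}\label{E:Surj}
i_X^*:H^0(\Mb_g,bD(s))\rightarrow H^0(F,bD(s))=H^0(F',bD(s))
\end{equation}
is surjective. Since $K=13\lambda-2\delta$, we have
\[
\mathcal N:=bD(s)-K=cL_t,\qquad c=\frac{bs-13}{12},\qquad 0<t\le\frac{12}s.
\]
Write $k=rc$, and apply Proposition \ref{P:Leading} with $A=e_0+10n+1$. We consider the pairs $(\alpha,\beta)$ with $\alpha\in[0,2r]^n$ divisible by $k_0$, and $\beta\in\Sigma_k$.

\smallskip
\noindent\textbf{Step 1: most pairs are good.}
Since $K|_F=K_F+\psi$ and $b$ is large, we have
\[
V_\alpha=H^0\big(F',\,r(bD(s)-K_{F'})+\textstyle\sum(\alpha_i-r)\psi_i\big).
\]
Put continuous metrics on the line bundles on $F'$. Call $(\alpha,\beta)$ \emph{good} if $\max|\phi_i|^{-2/r}$ is integrable on $F'$, where $(\phi_i)$ is a basis of $V_{\alpha,\beta}$, and if $V_{\alpha,\beta}$ defines a generically finite map.

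Fix a very ample $\mathcal H$ on the coarse space of $F'$. Since $F'$ is log terminal, there is $\eta>0$ such that $|\phi|^{-2/r}$ is integrable for every nonzero $\phi\in H^0(F',\eta r\mathcal H)$. For large $b$, the line bundle of $V_\alpha$ is the sum of $\eta r\mathcal H$ and a base point free bundle. As in the proof of (1), it follows that a pair is good whenever $\dim V_\alpha/V_{\alpha,\beta}<\frac12h^0(\eta r\mathcal H)$. By Proposition \ref{P:Leading} and \eqref{E:Sigma}, the proportion of pairs which are not good is at most $Cg^{e_0-A}c^{2n}\le C/g$.

\smallskip
\noindent\textbf{Step 2: the good pairs surround a lattice point.}
As $k\to\infty$, the sets $\frac1k\Sigma_k$ equidistribute in a convex body $\Delta$ \cite{LM,KK}. The class $(\frac23-\frac1g)\kappa-M\delta$ is big. Applying Lemma \ref{L:Seshadri} at each point of the orbit of $X$, we see that $\Delta$ contains a translate of the standard simplex of size $1/(Cg)$. So the points $\frac1r(\alpha,\beta)$ equidistribute in $\Omega:=[0,2]^n\times c\Delta$, and $c\Delta$ contains a cube of side $d^2$.

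Let $o$ be the centroid of $\Omega$. Its first $n$ coordinates equal $1$. Since $\dim\Omega<d$, we have $\Omega-\Omega\subset d\,(\Omega-o)$. Hence there is a lattice point $p\in o+\frac1d(\Omega-o)$ whose first $n$ coordinates equal $1$. It is interior to $\Omega$, so we may write
\[
p=v+(1,\ldots,1),\qquad v=(0,\beta_0),\qquad\beta_0\in\N^{d_B}.
\]
The point $p$ is the centroid of a translate of $(1-\frac1d)\Omega$ contained in $\Omega$. By Gr\"unbaum's inequality \cite{Gru}, every half-space whose boundary passes through $p$ contains at least $1/(4e)$ of the volume of $\Omega$. By Step 1, for large $g$ and $k$ the point $rp$ lies in the interior of the convex hull of the good pairs.

\smallskip
\noindent\textbf{Step 3: conclusion.}
Choose sections $f_i$ of $kL_t=r\mathcal N$ whose least terms $\phi_ix^{v_i}$ run through bases of the spaces $V_{\alpha,\beta}$, for all good pairs. Choose positive integral weights for which these least terms are the initial forms. By Step 2, $|x^v|^2/\max|x^{v_i}|^{2/r}$ is integrable on $\C^{d-n}$. Let $\phi\in H^0(F',bD(s))$, and regard $q_i$ as a fiber coordinate on the dual of $\psi_i$ over $F'$. Then the integral in Lemma \ref{L:Degeneration} is finite, by the definition of a good pair. So $\phi\,z^{\beta_0}$ is the initial form of a section of $K+\mathcal N=bD(s)$. By $(\dagger)$, $\phi$ lies in the image of \eqref{E:Surj}.
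\end{proof}

\subsection{Elliptic $m$-fold points}\label{S:mfold}
Let $\mathcal U_g$ be the stack of curves of genus $g$ with ample dualizing sheaf, whose singularities are nodes and elliptic $l$-fold points. By \cite{LP} and \cite[Section 2]{SmythII}, it is normal, and the complement of $\Mb_g$ has codimension at least two. The classes $\lambda$ and $\kappa$ are line bundles on $\mathcal U_g$. So $D(s)=\kappa-(12-s)\lambda$ extends to $\mathcal U_g$, together with all sections of its multiples.

\begin{proof}[Proof of the Corollary]
Part (1) follows from Main Result (1), since $D(s)$ is big on $\M_{1,m}$ iff $s>12-m$.

For (2), suppose first that $s\in(11-m,12-m)$. Attach $X$ to a curve in $\Mb_{1,m+1}(m)$ which has an elliptic $m$-fold point. By the surjectivity of \eqref{E:Surj}, the resulting curve is $s$-semistable. Semistability is open in $\mathcal U_g$, and smoothing the nodes gives an irreducible curve whose only singularity is an elliptic $m$-fold point. These curves form an irreducible family, parametrized by the pointed normalization and by attaching data in $(\C^*)^{m-1}$ \cite[Section 2.2]{SmythII}. So the general one is $s$-semistable.

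Now suppose $s>12-m$. Smooth the curve in part (1) along an arc $q_i=c_i\tau$, with $c_i\in\C^*$, and contract the elliptic component. We obtain a curve with an elliptic $m$-fold point. Its attaching data are given by the leading polar coefficients of a generator of the dualizing sheaf. These are fixed nonzero multiples of the $c_i$, so the general such curve arises in this way. The contraction increases the degree of $\lambda$ by $1$ and that of $\kappa$ by $m$ \cite[Section 3.2]{SmythII}. So every section of $kD(s)$ vanishes at the new limit, to order at least $k(s+m-12)>0$ along the arc.
\end{proof}

\begin{thebibliography}{AFSW17}

\bibitem[ACG11]{ACG} E.~Arbarello, M.~Cornalba, P.~Griffiths, \emph{Geometry of algebraic curves II}, Springer, 2011.

\bibitem[ADKP88]{ADKP} E.~Arbarello, C.~De Concini, V.~Kac, C.~Procesi, \emph{Moduli spaces of curves and representation theory}, Comm. Math. Phys. 117 (1988).

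\bibitem[AFS16]{AFS} J.~Alper, M.~Fedorchuk, D.~Smyth, \emph{Singularities with $\mathbb{G}_m$-action and the log minimal model program for $\Mb_g$}, J. Reine Angew. Math. 721 (2016).

\bibitem[AFSW17]{AFSW} J.~Alper, M.~Fedorchuk, D.~Smyth, F.~van der Wyck, \emph{Second flip in the Hassett--Keel program: a local description}, Compos. Math. 153 (2017), and its two sequels by the first three authors.

\bibitem[And13]{And} D.~Anderson, \emph{Okounkov bodies and toric degenerations}, Math. Ann. 356 (2013).

\bibitem[BG26]{BG} B.~Bakker, S.~Grushevsky, \emph{The asymptotic slopes of $\M_g$ and $\overline A_g$}, arXiv:2612.02343.

\bibitem[BK07]{BK} Z.~B\l ocki, S.~Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[BMMS14]{BMMS} P.~Buser, E.~Makover, B.~Muetzel, R.~Silhol, \emph{Quasiconformal embeddings of Y-pieces}, arXiv:1311.0687.

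\bibitem[Bol82]{Bol} B.~Bollob\'as, \emph{The asymptotic number of unlabelled regular graphs}, J. London Math. Soc. 26 (1982).

\bibitem[BPZ84]{BPZ} A.~Belavin, A.~Polyakov, A.~Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nuclear Phys. B 241 (1984).

\bibitem[BS88]{BS} A.~Beilinson, V.~Schechtman, \emph{Determinant bundles and Virasoro algebras}, Comm. Math. Phys. 118 (1988).

\bibitem[Bus92]{Buser} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CH88]{CH} M.~Cornalba, J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[Dem85]{Dem} J.-P.~Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).

\bibitem[DGK82]{DGK} V.~Deodhar, O.~Gabber, V.~Kac, \emph{Structure of some categories of representations of infinite-dimensional Lie algebras}, Adv. Math. 45 (1982).

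\bibitem[DGT21]{DGT} C.~Damiolini, A.~Gibney, N.~Tarasca, \emph{Conformal blocks from vertex algebras and their connections on $\Mb_{g,n}$}, arXiv:1901.06981.

\bibitem[EKL95]{EKL} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[FS87]{FS} D.~Friedan, S.~Shenker, \emph{The analytic geometry of two-dimensional conformal field theory}, Nuclear Phys. B 281 (1987).

\bibitem[Gr\"u60]{Gru} B.~Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. 10 (1960).

\bibitem[HH09]{HH1} B.~Hassett, D.~Hyeon, \emph{Log canonical models for the moduli space of curves: the first divisorial contraction}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[HH13]{HH2} B.~Hassett, D.~Hyeon, \emph{Log minimal model program for the moduli space of stable curves: the first flip}, Ann. of Math. 177 (2013).

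\bibitem[IK11]{IK} K.~Iohara, Y.~Koga, \emph{Representation theory of the Virasoro algebra}, Springer, 2011.

\bibitem[KK12]{KK} K.~Kaveh, A.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

\bibitem[Kol90]{Kol} J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem[K\"ur06]{Kur} A.~K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. 128 (2006).

\bibitem[LM09]{LM} R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ecole Norm. Sup. 42 (2009).

\bibitem[LP19]{LP} Y.~Lekili, A.~Polishchuk, \emph{A modular compactification of $\mathcal M_{1,n}$ from $A_\infty$-structures}, arXiv:1408.0611.

\bibitem[Mir07]{Mir1} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007); \emph{Weil--Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. 20 (2007).

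\bibitem[Mir13]{Mir2} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem[MP19]{MP} M.~Mirzakhani, B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem[MZ15]{MZ} M.~Mirzakhani, P.~Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).

\bibitem[Smy11a]{SmythI} D.~Smyth, \emph{Modular compactifications of the space of pointed elliptic curves I}, Compos. Math. 147 (2011).

\bibitem[Smy11b]{SmythII} D.~Smyth, \emph{Modular compactifications of the space of pointed elliptic curves II}, Compos. Math. 147 (2011), arXiv:1005.1083.

\bibitem[TV26]{TV} L.~Tasin, F.~Viviani, \emph{The Hassett--Keel program via $\Theta$-stability}, arXiv:2608.14099.

\bibitem[Wolf12]{Wolf} M.~Wolf, \emph{The Weil--Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. 91 (2012).

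\bibitem[Wol85]{Wol85} S.~Wolpert, \emph{On obtaining a positive line bundle from the Weil--Petersson class}, Amer. J. Math. 107 (1985).

\bibitem[Wol90]{Wol90} S.~Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. 31 (1990).

\end{thebibliography}

\end{document}
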